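\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
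\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\uX}{\underline{X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Sd}{\operatorname{Stab}^{\dagger}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pr}{\mathrm{pr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Stability conditions under weighted flips and flops of orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We follow the large volume component of the stability manifold through an elementary wall crossing of torus quotient stacks, in any dimension and for any weights and center. A crepant wall crossing preserves it. Otherwise it is obtained by gluing along the associated semiorthogonal decomposition. For root stacks this answers a question of Liu and Shen.
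\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The space of stability conditions \cite{Bri07} is expected to reflect birational geometry. The large volume limits of crepant birational models should lie in one connected component. A step of the minimal model program that is not crepant should correspond to a path from large volume to stability conditions glued along a semiorthogonal decomposition \cite{HL23}. Such steps involve weights in general, so their natural setting is that of Deligne--Mumford stacks.

In higher dimension these expectations could not be tested until C.~Li constructed stability conditions on all smooth projective varieties \cite{Li26}. A distinguished component was then singled out in \cite{LLL26}, the full support property was proved in \cite{Che26}, and twisted varieties were treated in \cite{ZLi26}. Deciding what belongs to the distinguished component is a separate problem. Even the geometric stability conditions can meet several components \cite{OY26}.

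In this paper we attach a large volume component $\Sd(\cX)$ to every smooth projective Deligne--Mumford stack, and determine how it changes in a wall crossing. For components $\Sigma_1,\Sigma_2$ belonging to the two pieces of a semiorthogonal decomposition, $\Sigma_1*\Sigma_2$ denotes the component containing their gluings (Definition \ref{def:glue}).

\begin{theorem}[Theorem \ref{thm:main}]
Let $\cX_+\dashrightarrow\cX_-$ be an elementary wall crossing (Definition \ref{def:wall}) with center $\cF$. Let $d\ge0$ be the sum of its weights.
\begin{enumerate}
\item If $d=0$, every window equivalence $D^b(\cX_+)\simeq D^b(\cX_-)$ carries $\Sd(\cX_+)$ onto $\Sd(\cX_-)$.
\item If $d>0$, then along the decomposition $D^b(\cX_+)=\langle D^b(\cF),\dots,D^b(\cF),D^b(\cX_-)\rangle$ we have
\[
\Sd(\cX_+)=\underbrace{\Sd(\cF)*\cdots*\Sd(\cF)}_{d}*\Sd(\cX_-).
\]
\end{enumerate}
\end{theorem}

The theorem covers weighted blow-ups of smooth projective varieties along smooth centers, all wall crossings between projective toric stacks, and root constructions. Liu and Shen \cite{LS24} constructed tilt stability conditions on surface root stacks, and asked whether they lie in the same component as the glued ones. The answer is yes, and its analogue holds in every dimension.

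\begin{theorem}[Theorem \ref{thm:root}]
Let $\uX$ be the $n$-th root stack of a smooth projective variety $X$ along a smooth divisor $C$. Then $\Sd(\uX)=\Sd(C)*\cdots*\Sd(C)*\Sd(X)$, with $n-1$ factors $\Sd(C)$. If $X$ is a surface, this component contains all tilt stability conditions.
\end{theorem}

Earlier results of this kind concern local geometries, low dimension, or special Fano varieties. For crepant maps they include threefold flops \cite{Tod08}, Kleinian singularities and orbisurfaces \cite{Bri09,LR22}, and local $\PP^2$ \cite{BM11}. Gluing was introduced in \cite{CP10}, with applications to double covers. Paths towards semiorthogonal decompositions were constructed for blow-ups of surfaces in \cite{Kar24} and for some Fano varieties in \cite{KRZ26}.

The difficulty is to keep the support property along a long path of central charges. Both sides of the wall crossing map to a projective variety $Y$. Locally on $Y$, the stack $\cX_+$ maps to a weighted projective stack, on which a suitable path exists. These maps do not glue, and stability conditions do not restrict to open sets.

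We overcome this by letting the volume of $Y$ tend to infinity, and taking an ultraproduct modulo objects of negligible mass. In this limit every semistable object is filtered by objects that do live on the members of a given affine cover of $Y$ (Lemma \ref{lem:fitting}). Hence the support property can be checked in local models, and the path lifts (Theorem \ref{thm:lift}). The limit sees Harder--Narasimhan filtrations only up to a small fraction of the mass. An adjunction argument removes this error (Proposition \ref{prop:exact}) and identifies the end of the path.

Two restrictions remain. We treat quotients by tori, and we require the weights to be the same on all components of the center. The second condition is automatic if the center is connected.

\subsection{Outline of paper}
Section \ref{sec:prelim} recalls stability conditions and windows. Section \ref{sec:calc} contains the local computations. Section \ref{sec:con} constructs $\Sd$, adapting ideas from \cite{Li26,Liu21,ZLi26}. Section \ref{sec:supp} proves the lifting theorem, and Section \ref{sec:wall} proves the main results.

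\subsection{Notation and conventions}
We work over $\CC$. A smooth projective stack is a smooth separated Deligne--Mumford quotient stack with projective coarse space. Except for the limits in Section \ref{sec:supp}, the categories carrying stability conditions are finite products of admissible subcategories of derived categories of such stacks. They are smooth and proper \cite{BLS16}. Functors between them are derived and of Fourier--Mukai type, so a functor $F$ has a left adjoint $F^L$ and a right adjoint $F^R$. Generation is understood up to shifts, cones and summands. We fix $\eta_0=1/100$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Bridgeland stability conditions}
Let $\sigma=(Z,\cP)$ be a stability condition on $\cD$. We write $\phi^\pm(E)$ for the extreme phases of $E$ and $m(E)=m_\sigma(E)$ for its mass. The expressions $E\ge\theta$, $E\le\theta$ and $E\in[\alpha,\beta]$ refer to all Harder--Narasimhan (HN) phases of $E$. The truncation triangle is $E_{>\theta}\to E\to E_{\le\theta}$, and $d(\sigma,\sigma')$ is the distance between slicings.

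Summing over the HN factors $A$ of $E$, put
\[
\ell_\theta(E)=\sum_{\theta-1<\phi(A)\le\theta}|Z(A)|\sin\pi(\theta-\phi(A)).
\]
This is a nonnegative additive function on the heart $\cP((\theta-1,\theta])$, evaluated on $H^0(E)$. Hence $\ell_\theta$ is subadditive on triangles, and so is $m=\frac\pi2\int\ell_\theta\,d\theta$.

Let $G$ be a generator. We denote by $\Stab(\cD)$ the space of numerical stability conditions with a \emph{mass-Hom bound} $\dim\Hom^*(G,E)\le Cm(E)$ \cite{HLR25}. Such a bound controls all Euler pairings, so it implies the support property for the full numerical Grothendieck group \cite{Che26}. Masses in one component are comparable, so $\Stab(\cD)$ is a union of components of the usual stability manifold.

\begin{theorem}[{\cite[Theorem 7.1, Lemma 6.4]{Bri07}, \cite[Proposition A.5]{BMS16}, \cite{Bay19}}]\label{thm:def}
Let $\sigma\in\Stab(\cD)$.
\begin{enumerate}
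\item A path of central charges starting at $Z_\sigma$ has at most one lift starting at $\sigma$. The lift can be continued as long as the constant in the support property stays bounded.
\item Let $Q$ be a quadratic form which is nonnegative on $\sigma$-semistable objects. A convex set of central charges which contains $Z_\sigma$, and on whose kernels $Q$ is negative definite, lifts continuously. The form $Q$ stays nonnegative on semistable objects.
\item Two stability conditions with the same central charge and distance less than $1$ are equal.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:var}
Let $\sigma_t$ be a path with $C^1$ central charges, and let $\Delta\subset\CC$ be a closed rectangle with sides parallel to the axes. Suppose $\dot Z_t(A)/Z_t(A)\in\Delta$ for all $\sigma_t$-semistable $A$. Then for $E\ne0$ the difference quotients of $\log m_t(E)+i\pi\phi_t^\pm(E)$ lie in $\Delta$.
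\end{lemma}

\begin{proof}
The stable factors of $E$ at $t_0$ remain stable near $t_0$. So $m_t(E)$ is at most the sum of their masses. Also $\phi^+_t(E)$ lies between the least and the greatest phase of those which make up the first HN factor, and similarly for $\phi^-_t$. This gives the required bounds on one-sided Dini derivatives.
\end{proof}

\subsection{Comparing phases}
Let $F$ be a functor between categories with stability conditions. It \emph{lowers phases by at most $\eta$} if $E\ge\theta$ implies $FE\ge\theta-\eta$. Raising phases is defined dually. It has \emph{amplitude at most $\eta$} if both hold. Note that $F$ lowers phases by at most $\eta$ if and only if $F^R$ raises them by at most $\eta$. The amplitude of the identity is the distance between the two slicings.

Every functor has finite amplitude and multiplies masses by at most a constant. Indeed, by smoothness $E$ is a summand of an extension of a bounded number of bounded shifts of $G\otimes\Hom^*(G,E)$. Together with Serre duality and the mass-Hom bound, this shows that $\Hom^*(G,E)$ determines $\phi^\pm(E)$ and $\log m(E)$ up to bounded errors. Now use $\Hom^*(G',FE)=\Hom^*(F^LG',E)$.

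\begin{lemma}\label{lem:phase}
Suppose $F$ kills no nonzero object and has amplitude at most $\delta\le1/8$.
\begin{enumerate}
\item If $FE\in[\alpha,\beta]$, then $E\in[\alpha-\delta,\beta+\delta]$.
\item Let $0\le\epsilon\le1/8$. Suppose that $Z(E)$ has phase in $[\alpha-\epsilon,\beta+\epsilon]$ whenever $E\neq0$, $FE\in[\alpha,\beta]$ and $\beta-\alpha\le1/4$. Then (1) holds with $\epsilon$ in place of $\delta$. If moreover $FF^L$ lowers phases by at most $\eta$, then $F$ has amplitude at most $\eta+\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $FE\ge\alpha>\gamma=\phi^-(E)$. Let $Q=E_{\le\gamma+\nu}$ with $\nu>0$ small. Since $F(E_{>\gamma+\nu})[1]\ge\gamma+7/8$, we have
\[
0\ne FQ\in[\min(\alpha,\gamma+7/8),\ \gamma+\nu+\delta].
\]
Thus $\alpha\le\gamma+\nu+\delta$. In case (2), $Z(Q)$ has phase both in $[\gamma,\gamma+\nu]$ and in $[\alpha-\epsilon,\gamma+\nu+\delta+\epsilon]$, so $\alpha-\epsilon\le\gamma+\nu$. Letting $\nu\to0$ gives the lower bounds. The upper bounds are dual.

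For the last claim, $A\ge\theta$ gives $FF^LA\ge\theta-\eta$, hence $F^LA\ge\theta-\eta-\epsilon$. So $F$ raises phases by at most $\eta+\epsilon$. The dual argument applies to $FF^R$, which is right adjoint to $FF^L$.
\end{proof}

\begin{lemma}\label{lem:close}
If $\sigma,\sigma'\in\Stab(\cD)$ and $d(\sigma,\sigma')\le1/10$, they lie in the same component.
\end{lemma}

\begin{proof}
Let $Z_t=(1-t)Z+tZ'$. If $E\in[\alpha,\beta]$ for $\sigma$ and $\beta-\alpha\le1/4$, then $Z_t(E)$ has phase in $[\alpha-\frac1{10},\beta+\frac1{10}]$ and $|Z_t(E)|\ge c\dim\Hom^*(G,E)$. Let $\sigma_t$ be the lift starting at $\sigma$. By Lemma \ref{lem:phase}(2) for the identity, $d(\sigma_t,\sigma)\le1/8$ implies $d(\sigma_t,\sigma)\le1/10$. By continuity the latter always holds. So the support constants are bounded and the lift reaches $t=1$. Theorem \ref{thm:def}(3) gives $\sigma_1=\sigma'$.
\end{proof}

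\subsection{Wall crossings and windows}
Let a torus $T$ act on a smooth connected quasi-projective variety $W$, with a good quotient $W\to Y$ and $Y$ projective. Put $\fX=[W/T]$. Each character $\chi$ defines a line bundle $\OO(\chi)$, whose sections are the eigenfunctions of character $\chi$. For a subtorus $\lambda\cong\Gm$ of $T$, let $|\chi|\in\ZZ$ be the weight of $\chi$ on $\lambda$. Fix $\xi$ with $|\xi|=1$.

\begin{definition}\label{def:wall}
These data form an \emph{elementary wall crossing} if the following hold.
\begin{enumerate}
\item $W^\lambda\neq\emptyset$, and every stabilizer is finite or has identity component $\lambda$.
\item The conormal bundle of $W^\lambda$ has the same $\lambda$-weights on all components, and both signs occur.
\end{enumerate}
Let $a_0,\dots,a_m$ be the positive weights and $\kappa_+$ their sum. Let $-\kappa_-$ be the sum of the negative weights. Let $S_+\subset W$ (resp.\ $S_-$) be cut out, locally on $Y$, by the eigenfunctions of positive (resp.\ negative) weight. The two sides and the center are
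\[
\cX_\pm=[(W\setminus S_\pm)/T],\qquad\cF=[W^\lambda/(T/\lambda)].
\]
\end{definition}

These are smooth projective stacks. The two sides are the GIT quotients over $Y$ for the characters $\pm\xi$. Let $\cG_{[j,l)}\subset D^b(\fX)$ consist of the complexes whose restriction to $W^\lambda$ has weights in $[j,l)$, where $\OO(\chi)$ has weight $|\chi|$. Let $\iota\colon S_-\to W$ be the inclusion and $\varpi\colon S_-\to W^\lambda$ the Bia\l ynicki-Birula retraction.

\begin{theorem}[\cite{BFK19,HL15}]\label{thm:window}
Restriction gives equivalences $\cG_{[j,j+\kappa_\pm)}\simeq D^b(\cX_\pm)$. The functor $M\mapsto(\iota_*\varpi^*M)(j\xi)$ identifies $D^b(\cF)$ with a full subcategory $\cZ_j\subset D^b(\fX)$. For $l-j>\kappa_-$ we have
\[
\cG_{[j,l)}=\langle\cZ_j,\cG_{[j+1,l)}\rangle .
\]
\end{theorem}

\section{Calculation on wall crossings}\label{sec:calc}

\subsection{Weighted projective stacks}
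By a weighted projective stack we mean $\PP=[(\mathbb A^{m+1}\setminus0)/\Gamma]$. Here $m\ge0$, $\Gamma$ is diagonalizable with identity component $\Gm$, and the coordinates $x_i$ are eigenfunctions of weights $a_i>0$. Its \emph{window} is
\[
\cW=\{\chi\in\Hom(\Gamma,\Gm):0\le|\chi|<\textstyle\sum a_i\}.
\]
The $\OO(\chi)$ with $\chi\in\cW$ form a full strong exceptional collection. The window of a product $\bP$ of such stacks is the product of the windows. By Hilbert's syzygy theorem, every coherent sheaf on $\bP$ has a finite left resolution by sums of line bundles.

\begin{lemma}\label{lem:res}
Let $S$ be a smooth stack, $p\colon\bP\times S\to S$ the projection, and $K\in D^b(\bP\times S)$. Suppose $p_*K(-\chi)$ lies in degrees $\le0$ for all $\chi\in\cW$. Then $K$ is an iterated extension of objects $\OO(\chi)\boxtimes M[j]$, with $\chi\in\cW$, $M$ a coherent sheaf and $j\ge0$.
\end{lemma}

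\begin{proof}
Take the last $\chi$ in the exceptional collection with $p_*K(-\chi)\ne0$. The cone of $\OO(\chi)\boxtimes p_*K(-\chi)\to K$ satisfies the hypothesis, and its last such character comes earlier.
\end{proof}

Consider the finite flat covers
\[
(\PP^1)^m\xrightarrow{\ q\ }\PP^m\xrightarrow{\ r\ }\PP,
\]
where $q$ is the quotient by the symmetric group and $r$ is given by $x_i=y_i^{a_i}$.

\begin{lemma}\label{lem:cover}
The following hold, also after taking a product with another stack.
\begin{enumerate}
\item $q^*q_*E$ is an iterated extension of objects $\gamma^*E\otimes N^{-1}$, where $\gamma$ is a permutation and $N$ is a line bundle of nonnegative multidegree.
\item $r^*r_*E$ is an iterated extension of objects $\gamma^*E(-j)$, where $\gamma$ is a diagonal automorphism and $j\ge0$.
\item For $\varepsilon\in\{0,1\}^m$, the bundle $q_*\OO(-\varepsilon)$ is a sum of line bundles $\OO(-j)$ with $0\le j\le m$. Every such $j$ occurs for some $\varepsilon$.
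\item $r_*\OO(-j)=\bigoplus\OO(-\chi)$, summed over all $(e,\chi)$ with $0\le e_i<a_i$ and $|\chi|=j+\sum e_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Corollary 4.2]{Li26}. For (2), the fiber product $\PP^m\times_\PP\PP^m$ is a disjoint union, indexed by $\Gamma/\Gm$, of complete intersections $\{y_i'^{\,a_i}=c_iy_i^{a_i}\}$ in $\PP^{2m+1}$. Factoring each equation into linear forms filters the structure sheaf by sheaves $\OO(-j)$ on graphs of diagonal automorphisms.

For (3), the twist $q_*\OO(-\varepsilon)(l)$ has cohomology only in degree $0$ if $l\ge0$, and only in degree $m$ if $l<0$. Horrocks' criterion gives the splitting and the range of $j$. If some $j$ were missing, there would be $E\ne0$ with $H^*(q^*E(-\varepsilon))=0$ for all $\varepsilon$, which is impossible. Part (4) holds because the monomials $y^e$ form a basis of $\CC[y]$ over $\CC[x]$.
\end{proof}

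\subsection{Local charts}
Fix an elementary wall crossing and an embedding of $Y$ in a projective space $P$. Let $h\colon\cX_+\to P$ be the resulting map.

\begin{lemma}\label{lem:chart}
Every point of $Y$ has a neighborhood $U=\{z\ne0\}\subset P$, with $z$ a homogeneous form, such that $\fX_U=[\Spec A/\Gamma]$ for a subgroup $\Gamma\subset T$ with identity component $\lambda$, and one of the following holds.
\begin{itemize}
\item (Central chart.) The ideal of $S_+$ is generated by a regular sequence of eigenfunctions $x_0,\dots,x_m$ of weights $a_0,\dots,a_m$.
\item (Noncentral chart.) There is an invertible eigenfunction $x_0$ of positive weight.
\end{itemize}
In either case these functions define a weighted projective stack $\PP$ and a finite morphism $f\colon\cX_{+,U}\to\PP\times U$. For $\chi$ in the window of $\PP$, the line bundles $\OO(\chi)$ generate $D^b(\cX_{+,U})$, and the complexes $h_*\OO(-\chi)$ are sheaves on $U$.
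\end{lemma}

\begin{proof}
Let $v\in W$ lie on the closed orbit over the given point, and put $\Gamma=T_v\cdot\lambda$. Every eigenfunction on this orbit extends to an eigenfunction over a neighborhood $U$. It becomes invertible after shrinking $U$, because disjoint closed invariant sets have disjoint images in $Y$. Applied to a basis of the characters of $T/\Gamma$, this gives an equivariant map $W_U\to T/\Gamma$. Let $\Spec A$ be the fiber through $v$.

If $v\notin W^\lambda$, the same argument gives $x_0$. If $v\in W^\lambda$, then $S_+$ is smooth, and its conormal space at $v$ is the positive part of the cotangent space. Lift an eigenbasis of it and shrink $U$.

The map $\cX_{+,U}\to\PP$ is affine, which gives generation. The map $f$ is affine and proper, hence finite. Higher direct images can only occur in a central chart, where they are eigenspaces of $H^{m+1}_{(x)}(A)$. This module is filtered by copies of $x^{-e}A/(x)$ with all $e_i\ge1$. The weights of $A/(x)$ are nonpositive, so the weights of the module are at most $-\kappa_+<-|\chi|$.
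\end{proof}

\section{Construction of stability conditions}\label{sec:con}

\subsection{Inducing and gluing}
Let $\tau\in\Stab(\cE)$. We call $\Phi\colon\cD\to\cE$ \emph{$\eta$-good} if the image of $\Phi^L$ generates $\cD$ and $\Phi\Phi^L$ lowers phases by at most $\eta$. For $\eta=0$ the next result is due to Polishchuk \cite{Pol07}. For modules over an Azumaya algebra it is proved in \cite{ZLi26}, and we follow the same plan.

\begin{proposition}\label{prop:induce}
Let $\Phi$ be $\eta$-good with $\eta\le\eta_0$. There is a unique $\sigma=\Phi^\sharp\tau\in\Stab(\cD)$ with central charge $Z=Z_\tau\circ\Phi$ for which $\Phi$ has amplitude at most $\eta$. It satisfies $\frac13m_\sigma(E)\le m_\tau(\Phi E)\le3m_\sigma(E)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Auxiliary t-structures.}
In the Ind-completion of $\cD$, take the t-structure generated by $\Phi^L\cP_\tau(>\theta)$. Let $A\to E\to B$ be the truncation of $E\in\cD$. For the Ind-extensions of the t-structures of $\tau$ we have $\Phi A>\theta-\eta$ and $\Phi B\le\theta$.

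Approximating $\tau$ by a rational stability condition, we find a bounded t-structure with noetherian heart \cite[Proposition 5.0.1]{AP06} for which $\Phi A$ lies in degrees $\le0$ and $\Phi B$ in degrees $\ge0$. The truncations of $\Phi A$ and $\Phi E$ to negative degrees then agree, and $H^0(\Phi A)\subset H^0(\Phi E)$. Hence $\Phi A\in\cE$. So $\Hom^*(\Phi^LG,A)$ is finite dimensional, and $A\in\cD$ by smoothness.

We obtain nested bounded t-structures $(\cQ_{>\theta},\cQ_{\le\theta})$ on $\cD$. Writing $\cQ(\alpha,\beta]=\cQ_{>\alpha}\cap\cQ_{\le\beta}$, we have
\begin{equation}\label{eq:Q}
\Phi\,\cQ(\alpha,\beta]\subset\cP_\tau((\alpha-\eta,\beta]).
\end{equation}

\textbf{Step 2: Tilting.}
Let $\mathcal B=\cQ(\theta-\frac12,\theta+\frac12]$ and write $e^{-i\pi\theta}Z=\mathsf r+i\mathsf w_\theta$. Let $\mathcal T\subset\mathcal B$ consist of the objects whose nonzero quotients have $\mathsf w_\theta>0$. Let $\mathcal S$ consist of those whose subobjects have $\mathsf w_\theta\le0$. These classes are orthogonal and closed under extensions. By \eqref{eq:Q} they contain $\cQ(\theta+\eta,\theta+\frac12]$ and $\cQ(\theta-\frac12,\theta]$ respectively. To see that they form a torsion pair, it remains to decompose $M\in\cQ(\theta,\theta+\eta]$.

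Call $N\subset M$ strict if $N$ and $M/N$ lie in $\cQ(\theta,\theta+\eta]$. On that category $\mathsf r\ge\frac12m_\tau\circ\Phi$, so $Z$ takes finitely many values on strict subobjects. Any $N\subset M$ becomes strict in two moves. First replace it by its part in $\cQ_{>\theta}$, and then enlarge it by the part of $M/N$ in $\cQ_{>\theta+\eta}$. The first move does not decrease $\mathsf w_\theta$, and the second increases it unless it is trivial. Choose a strict $N$ with maximal $\mathsf w_\theta$, and among these with minimal $\mathsf r$. Then $N\in\mathcal T$ and $M/N\in\mathcal S$.

Tilting gives t-structures $(\cR_{>\theta},\cR_{\le\theta})$ with $\cQ_{>\theta+\eta}\subset\cR_{>\theta}\subset\cQ_{>\theta}$. They are nested. Otherwise there is a nonzero map from $\cR_{>\theta'}$ to $\cR_{\le\theta}$ with $\theta<\theta'<\theta+\eta$. After truncating we may assume that its source and target lie in $\cQ(\theta,\theta+2\eta]$. Its image $I$ in $\mathcal B$ lies in $\cR_{>\theta'}\cap\cR_{\le\theta}\subset\cQ(\theta,\theta+\eta]$. So $\mathsf w_{\theta'}(I)>0\ge\mathsf w_\theta(I)$, which contradicts \eqref{eq:Q}.

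\textbf{Step 3: The slicing.}
Let $0\ne S\in\cR_{>\alpha}\cap\cR_{\le\beta}$ with $\beta-\alpha\le1/10$. Then $Z(S)$ has phase in $(\alpha,\beta]$ and $\Phi S\in[\alpha-\eta,\beta+\eta]$. In particular $|Z(S)|\ge\frac12m_\tau(\Phi S)$, which is bounded away from zero. So truncations cut $S$ into a bounded number of nonzero pieces. A piece that cannot be cut lies in $\cP(\psi):=\bigcap_{\alpha<\psi}\cR_{>\alpha}\cap\cR_{\le\psi}$, where $\psi$ is the phase of its central charge. Thus $\cP$ is a slicing compatible with $Z$. The functor $\Phi$ has amplitude at most $\eta$, and $m_\tau\circ\Phi\le2m_\sigma$. The mass-Hom bound follows by adjunction.

Let $S$ be the part of an object $E$ with phases in $(\theta-\frac14,\theta+\frac14]$. In the heart $\cP_\tau((\theta-\frac12,\theta+\frac12])$, the object $\Phi S$ is a subquotient of $H^0(\Phi E)$. Hence $m_\sigma(S)\le2\ell_{\theta+1/2}(\Phi E)$. Integrating over $\theta$ gives the other mass estimate. Uniqueness follows from Lemma \ref{lem:phase}(1) and Theorem \ref{thm:def}(3).
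\end{proof}

By Lemmas \ref{lem:phase}(1) and \ref{lem:close}, the component of $\Phi^\sharp\tau$ is constant when $\tau$ moves in a connected family for which $\Phi$ is $\eta_0$-good.

Let $\cD=\langle\cD_1,\cD_2\rangle$, with triangles $\pr_2E\to E\to\pr_1E$, and let $\sigma_i\in\Stab(\cD_i)$. Suppose that for semistable $A_i\in\cD_i$
\begin{equation}\label{eq:glue}
\Hom(A_1,A_2[1])=0\quad\text{whenever }\phi(A_1)>\phi(A_2).
\end{equation}
This group equals $\Hom(\pr_2\pr_1^LA_1,A_2)$, so $\pr=(\pr_1,\pr_2)$ is $0$-good. Since functors have finite amplitude, \eqref{eq:glue} always holds after lowering the phases of $\sigma_1$ by a large constant, uniformly on compact sets of pairs.

\begin{definition}\label{def:glue}
Under \eqref{eq:glue}, we call $\pr^\sharp(\sigma_1,\sigma_2)$ the \emph{gluing} of $\sigma_1$ and $\sigma_2$. It is glued in the sense of \cite{CP10}. For components $\Sigma_i\subset\Stab(\cD_i)$, all gluings of members of $\Sigma_1$ and $\Sigma_2$ lie in one component, denoted $\Sigma_1*\Sigma_2$. Iterated products are bracketed from the right.
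\end{definition}

\subsection{Products with weighted projective stacks}
We need a version of the families in \cite{Liu21,Li26,LLL26} with an independent volume on each factor. We obtain it by deforming a glued stability condition, as Kawatani does for categories of morphisms \cite{Kaw21}.

Let $\Omega=\{\Im w<0\}\cup\{\frac12\}\subset\CC$, and take arguments in $[-\pi,0]$. Given $\sigma=(Z,\cP)\in\Stab(\cD)$ and $E\in\cD\boxtimes D^b(\PP^1)$, put
\[
E_0=p_*E(-1),\quad E_1=p_*E,\quad x=Z(E_0),\quad y=Z(E_1)-Z(E_0),\quad Z_w=x+wy .
\]
Thus $Z_w(A\boxtimes\OO(j))=(j+w)Z(A)$.

\begin{proposition}\label{prop:P1}
For $w\in\Omega$ there is a unique stability condition $\sigma_w$ with central charge $Z_w$ such that, for $A\in\cP(\theta)$, the object $A\boxtimes\OO(j)$ is semistable of phase $\theta+\frac1\pi\arg(j+w)$ and $A\boxtimes\OO_{\mathrm{pt}}$ is semistable of phase $\theta$. It is continuous in $(\sigma,w)$. Its semistable objects satisfy
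\begin{equation}\label{eq:disc}
\Im(y/Z_w)\ge0,\qquad|\Im w|\,|y|\le|Z_w|,
\end{equation}
and also $|y|\le4|Z_w|$ if $\Re w=\frac12$.
\end{proposition}

\begin{proof}
The functor $E\mapsto(E_0,E_1)$ is $0$-good, and we use it to induce $\sigma_{1/2}$. An object is semistable when $E_0$ and $E_1$ are semistable of the same phase. Hence the forms
\[
Q_1=\Im(\bar xy),\qquad Q_2=4|Z_{1/2}|^2-|y|^2,\qquad Q_0=C|Z_{1/2}|^2-\|\cdot\|^2
\]
are nonnegative on semistable objects, for suitable $C$. On $\ker Z_w$ we have
\[
Q_0+NQ_1=\big(C|w-\tfrac12|^2+N\Im w\big)|y|^2-\|\cdot\|^2 .
\]
This is negative definite for $w$ in a closed disc, and these discs exhaust $\Omega$ as $N\to\infty$. Theorem \ref{thm:def}(2) gives the family $\sigma_w$, with $Q_1\ge0$ on semistable objects. For $\Im w<0$ this says that $y/Z_w$ lies in the disc $\{0\}\cup\{u:\Im(1/u)\le\Im w\}$, which gives \eqref{eq:disc}. The same argument shows $Q_2\ge0$ for $|w-\frac12|\le\frac14$, so that $|y|\le4|Z_w|$ there.

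Let $A$ be stable, and let $M$ be a line bundle or a point on $\PP^1$, shifted so as to be a Kronecker module. The subobjects of $A\boxtimes M$ in $\cP_{1/2}(\theta)$ come from submodules of $M$. So $A\boxtimes M$ is semistable for $w\in\Omega$ near $\frac12$, by slope stability of $M$.

Suppose it is semistable at some $w$ with $\Im w<0$. Its value of $y/Z_w$ is on the boundary of the disc, and is a convex combination of the values of its stable factors. These values are therefore equal. So the factors keep equal phases near $w$. The set of $w$ where $A\boxtimes M$ is semistable is thus open and closed, and it is all of $\Omega$.

The triangle $E_1\boxtimes\OO\to E\to E_0\boxtimes\OO(-1)[1]$ shows that any stability condition with the stated phases satisfies
\[
\cP_{1/2}(\theta)\subset\cP_w([\theta+\alpha,\theta+\beta]),\qquad\alpha=\tfrac1\pi\arg w,\quad\beta=1+\tfrac1\pi\arg(w-1).
\]
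As $\beta-\alpha<1$, Theorem \ref{thm:def}(3) gives uniqueness. It also identifies $\sigma'_{w'}$ with a small deformation of $\sigma_w$ when $(\sigma',w')$ is near $(\sigma,w)$. This is continuity.
\end{proof}

By uniqueness, for $\Im w<0$ the $\sigma_w$-phases of $E(1)$ are the $\sigma_{w+1}$-phases of $E$.

\begin{proposition}\label{prop:model}
On each product $\bP=\PP_1\times\dots\times\PP_s$ of weighted projective stacks there is a continuous family $\tau_\bb$, $\bb\in[0,\infty)^s$, with the following properties. Single out a factor $\PP$ with parameter $b$. Let $p$ be the projection along it, and $\tau'$ the stability condition on the remaining factors. The constants $C$ do not depend on $\bb$.
\begin{enumerate}
\item $Z(E)=\sum_{\chi\in\cW}c_{|\chi|}(b)\,Z_{\tau'}(p_*E(-\chi))$. Here $c(b;u)=\sum c_j(b)u^j$ is a polynomial that depends only on the weights $a_i$. It is divisible by $\prod\frac{1-u^{a_i}}{1-u}$, and $c(b;1)=m!\prod a_i$.
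\item If $|\chi|\ge0$, then $-\otimes\OO(\chi)$ does not lower phases. For fixed $\chi$ and $b\ge1$ it has amplitude at most $C/b$, changes $\log m$ by at most $C/b$, and satisfies $|Z(E(\chi))-Z(E)|\le Cm(E)/b$.
\item If $b=0$, the functor $E\mapsto\bigoplus_{\chi\in\cW}p_*E(-\chi)$ has amplitude $0$ and changes $\log m$ by at most $C$.
\item $|\partial_bZ|\le C|Z|$ on semistable objects, and masses are nondecreasing in $b$.
\item Zero-dimensional sheaves are semistable of phase $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a point, with $Z=\dim$, and iterate Proposition \ref{prop:P1}. This gives a continuous family on $(\PP^1)^N$ indexed by $\Omega^N$. It does not depend on the order of the factors, because this is true of the central charges and true at $(\frac12,\dots,\frac12)$. So any factor may be regarded as the last one. For $w=\frac12-ib$, the analogues of (2) and (4) follow from Lemma \ref{lem:var}. The first claim of (2) extends to $b=0$ by continuity.

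Give each of the $m$ lines in the cover of $\PP$ the parameter $w=\frac12-ib$. By Lemma \ref{lem:cover}(1), $q^*q_*$ does not raise phases. So $q^*$ is $0$-good, and we obtain a continuous family on products of projective spaces. It is invariant under diagonal automorphisms. Indeed, this holds at $\bb=0$ by Lemma \ref{lem:cover}(3), and the central charges are invariant. By Lemma \ref{lem:cover}(2), $r^*$ is $0$-good too. This defines $\tau_\bb$.

Properties (2), (4) and (5) are inherited from the cover. The central charge is
\[
Z(E)=\sum_{\varepsilon\in\{0,1\}^m}(1-w)^{\sum\varepsilon_i}\,w^{m-\sum\varepsilon_i}\,Z_{\tau'}\big(p_*(E\otimes r_*q_*\OO(-\varepsilon))\big).
\]
For $b=0$, an object is semistable exactly when the objects in this sum are semistable of the same phase. Lemma \ref{lem:cover}(3),(4) now give (1) and (3).
\end{proof}

\subsection{The large volume component}
Let $\cX$ be a smooth projective stack. Choose a quasi-finite map $g\colon\cX\to\bP$ to a product of projective spaces. Choose a vector bundle $V$ which is \emph{generating}, meaning that each fiber contains all irreducible representations of the stabilizer. The functor $\Phi=g_*(V^\vee\otimes-)$ is conservative on quasi-coherent complexes, and $\Phi\Phi^L$ is the tensor product with the sheaf $g_*\mathcal End(V)$. Resolve this sheaf by line bundles. Proposition \ref{prop:model}(2) shows that $\Phi$ is $\eta$-good for $\tau_\bb$, with $\eta\to0$ as $\min b_i\to\infty$.

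\begin{definition}
$\Sd(\cX)$ is the component of $\Stab(D^b(\cX))$ that contains $\Phi^\sharp\tau_\bb$ for $\min b_i\gg0$.
\end{definition}

\begin{proposition}\label{prop:dagger}
$\Sd(\cX)$ does not depend on $(g,V)$. In particular it is invariant under tensoring with line bundles.
\end{proposition}

\begin{proof}
Given two choices, put $g=(g_1,g_2)$ and $V=V_1\oplus V_2$. Since both $g_i$ are quasi-finite, Lemma \ref{lem:res} applies to $g_*\mathcal End(V)$ in either direction. So $\Phi$ is $\eta_0$-good as soon as one of $\bb_1,\bb_2$ is large, whatever the other may be. This set of parameters is connected. At $(\bb_1,0)$ the functor $\Phi_1$ has amplitude at most $\eta_0$, by Proposition \ref{prop:model}(3). So the induced stability condition is within $2\eta_0$ of $\Phi_1^\sharp\tau_{\bb_1}$. The same holds at $(0,\bb_2)$, and Lemma \ref{lem:close} concludes.
\end{proof}

\section{Support property}\label{sec:supp}

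In this section we show that, at large volume on a base, the support property along a path can be checked locally on the base. Let $P$ be a projective space, possibly a point. All categories and functors are linear over $D^b(P)$.

\subsection{Limits of stability conditions}
We consider sequences $(\sigma_k)$ in $\Stab(\cD)$, defined for large $k$, with central charges $Z_k$ and masses $m_k$. A functor is \emph{bounded} if its amplitude, and the factor by which it can increase masses, are bounded independently of $k$. Two sequences on $\cD$ are \emph{comparable} if the identity is bounded in both directions. A sequence is \emph{slow} if the functors $-\otimes\OO(\pm1)$ are bounded with amplitude $o(1)$, and
\begin{equation}\label{eq:slow}
|Z_k(E(1))-Z_k(E)|\le o(1)\,m_k(E)
\end{equation}
uniformly in $E$.

A \emph{limit} is a choice of a nonprincipal ultrafilter on the indices and of numbers $\nu_k>0$. In the ultrapower of $\cD$, take the sequences $(E_k)$ with uniformly bounded phases and $m_k(E_k)=O(\nu_k)$. Let $\widehat\cD$ be their Verdier quotient by the sequences with $\lim m_k(E_k)/\nu_k=0$. Bounded functors, and adjunctions between them, pass to $\widehat\cD$.

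After dividing by $\nu_k$ and taking limits, $Z$, $m$ and $\ell_\theta$ become functions on $\widehat\cD$. They are invariant under isomorphism, by subadditivity. Let $\mu_E$ be the weak limit of $\nu_k^{-1}\sum|Z_k(A)|\delta_{\phi(A)}$, where $A$ runs over the HN factors of $E_k$. This measure is also invariant, since $\theta\mapsto\ell_\theta(E)$ is its convolution with a fixed nonzero function of compact support. Let $\widehat\cP(I)$ consist of the objects whose measure is concentrated on $I$.

The pair $(\widehat\cP(>\theta),\widehat\cP(\le\theta))$ is a t-structure. Indeed, truncating $E_k$ at numbers $\theta_k$ which decrease to $\theta$ slowly enough splits $\mu_E$ as required. A morphism from the first class to the second is represented by a map of sequences $A\to B$. With $\theta_k$ chosen for $B$, the maps $A_{>\theta_k}\to A$ and $B\to B_{\le\theta_k}$ are invertible in $\widehat\cD$. So the morphism vanishes.

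The category $\widehat\cP(\theta)$ is abelian, and $m=|Z|$ is additive on it. To see this, form kernels and cokernels in $\widehat\cP((\theta-\frac12,\theta+\frac12])$. Their measures lie on one side of $\theta$ and their central charges lie in $\RR e^{i\pi\theta}$, so they belong to $\widehat\cP(\theta)$.

Now let the sequence be slow. For $z\in H^0(P,\OO(e))$, call $E\in\widehat\cD$ \emph{$z$-local} if $z\colon E(-e)\to E$ is invertible. Since $\OO(1)$ preserves all the above t-structures, truncations of local objects are local. Bounded functors preserve local objects. Lemma \ref{lem:phase} holds with the same proof for categories of local objects, provided the adjoints in its last claim exist.

A \emph{cover} is a finite set of forms $z_1,\dots,z_s$ without a common zero on $P$.

\begin{lemma}\label{lem:fitting}
For a slow sequence and a cover, every $E\in\widehat\cP(\theta)$ has a finite filtration in $\widehat\cP(\theta)$ in which each factor is $z_i$-local for some $i$.
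\end{lemma}

\begin{proof}
Let $z=z_1$ have degree $e$. Let $I_n\subset E$ be the image of $z^n$, and put $M=\lim m(I_n)$. By \eqref{eq:slow}, twisting preserves the mass on $\widehat\cP(\theta)$. So the kernel and the cokernel of $z\colon I_n(-e)\to I_n$ both have mass $m(I_n)-m(I_{n+1})$, which tends to $0$.

Represent $I_n\to E$ by maps $I_{n,k}\to E_k$. After truncating, their phases are bounded uniformly in $n$ and $k$. Choose $n(k)\to\infty$ so slowly that, for almost all $k$, the following normalized quantities are within $1/n(k)$ of their limits for the fixed value $n=n(k)$:
\begin{itemize}
\item the masses of $I_{n,k}$ and of the cone of $z$ on it;
\item the masses of the parts of $I_{n,k}$ and of $\mathrm{cone}(I_{n,k}\to E_k)$ with phases outside $[\theta-\frac1n,\theta+\frac1n]$.
\end{itemize}
Then $I=(I_{n(k),k})$ is a $z$-local subobject of $E$ in $\widehat\cP(\theta)$, of mass $M$. Being local, it is contained in every $I_n$. So the image $I_n/I$ of $z^n$ on $E/I$ has mass tending to $0$. This property passes to quotients.

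Repeat with $z_2$ on $E/I$, and so on. On the last quotient $Q$, the images of all $z_i^n$ have mass tending to $0$. But the Koszul complex of $z_1^n,\dots,z_s^n$ is exact. Hence the cone of $\bigoplus Q(-n\deg z_i)\to Q$ has phases at least $\theta+1$, and these images generate $Q$. So $Q=0$.
\end{proof}

A limit ignores HN factors of small relative mass. The next proposition shows that they cannot spoil a uniform phase estimate.

\begin{proposition}\label{prop:exact}
Let $\cD,\cD'$ carry slow sequences, and let $F\colon\cD\to\cD'$ and $F^R$ be bounded. Fix a cover. Suppose that in every limit $F$ lowers the phases of $z_i$-local objects by at most $\delta$, for all $i$. Then $F$ lowers phases by at most $\delta+o(1)$ as $k\to\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:fitting} and adjunction, in every limit $F$ sends $\widehat\cP(\theta)$ to objects $\ge\theta-\delta$, and $F^R$ sends $\widehat\cP'(\theta)$ to objects $\le\theta+\delta$. It follows that
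\[
\int_{-\infty}^{\theta-\delta}\ell'_\gamma(FE)\,d\gamma\le o(1)\,m_k(E)
\]
uniformly for $\sigma_k$-semistable $E$ of any phase $\theta$. Indeed, a sequence of counterexamples, shifted to have phases in $[0,1]$ and normalized by its own mass, would contradict the first statement. By subadditivity the inequality holds for all $E>\theta$.

Fix $\delta'>\delta$ and consider the functors
\[
L(E)=(FE)_{\le\theta-\delta'}\ \text{ on }\cP_k(>\theta),\qquad R(B)=(F^RB)_{>\theta}\ \text{ on }\cP'_k(\le\theta-\delta').
\]
By the inequality and its dual, for large $k$ and all $\theta$ both multiply masses by at most $\frac12$. They are adjoint, so $LE$ is a direct summand of $LRLE$. Hence $m'_k(LE)\le\frac14m'_k(LE)$, and $LE=0$.
\end{proof}

\subsection{Lifting paths}
In the next theorem the functors $\Psi_i$ are the local models. No compatibility between them is required, apart from the existence of the global central charges $Z^t_k$.

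\begin{theorem}\label{thm:lift}
Let $(\sigma_k)$ be a slow sequence on $\cD$ and $(z_i)$ a cover. Let $Z^t_k$, $t\in[0,1]$, be piecewise $C^1$ paths of central charges. Assume that they satisfy \eqref{eq:slow} uniformly in $t$, and that
\[
|Z_k^t(E)|+|\partial_tZ_k^t(E)|\le Cm_k(E).
\]
For each $i$ let $\tau^t_{i,k}$ be piecewise $C^1$ paths in $\Stab(\cE_i)$, slow for each $t$, with $|\partial_tZ|\le C|Z|$ on semistable objects. Let $\Psi_i\colon\cD\to\cE_i$ be bounded, and let $\eta\le\eta_0$. Suppose that in every limit the functor $\Psi_i$ between $z_i$-local objects has both adjoints, and that on these objects:
\begin{enumerate}
\item $m(E)\le Cm_{\tau_i^0}(\Psi_iE)$, and $\Psi_i$ has amplitude at most $1/20$ from $\sigma$ to $\tau_i^0$;
\item $Z^t=Z_{\tau_i^t}\circ\Psi_i$ for all $t$;
\item $\Psi_i\Psi_i^L$ lowers $\tau_i^t$-phases by at most $\eta$ for all $t$.
\end{enumerate}
Then for large $k$ the component of $\sigma_k$ contains a stability condition $\sigma'_k$ with central charge $Z_k^1$. The sequence $(\sigma'_k)$ is slow and comparable with $(\sigma_k)$. In every limit, $\Psi_i$ has amplitude at most $\eta$ from $\sigma'$ to $\tau_i^1$ on $z_i$-local objects.
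\end{theorem}

\begin{proof}
Precede the path by the segment from $Z_k$ to $Z_k^0$, keep the models constant on this segment, and reparametrize by $[0,1]$. There is $C_0\ge1$ with the following property in every limit. If $E\ne0$ is $z_i$-local and $\Psi_iE\in[\alpha,\beta]$ for $\tau_i^t$, with $\beta-\alpha\le\frac14$, then
\begin{equation}\label{eq:sector}
Z^t(E)\text{ has phase in }[\alpha-\tfrac1{20},\beta+\tfrac1{20}],\qquad m(E)\le C_0|Z^t(E)|.
\end{equation}
Here $m$ is still the mass for $\sigma$. On the original path this follows from (1), (2) and Lemma \ref{lem:var}. For the central charge of $\sigma$ it follows from Lemma \ref{lem:phase}(1). On the segment it then holds by convexity.

Let $t_k\le1$ be maximal such that the path lifts to $\sigma_k^t$ on $[0,t_k]$, with $m_k\le3C_0\,m_{\sigma_k^t}$ throughout. This inequality bounds the support constant, so the maximum is attained. By Lemma \ref{lem:var}, phases and logarithms of masses are Lipschitz on $[0,t_k]$, uniformly in $k$.

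If the amplitude of $-\otimes\OO(1)$ for $\sigma_k^t$ is at most $1/8$, then it is $o(1)$, by Lemma \ref{lem:phase}(2) and \eqref{eq:slow}. By continuity it is $o(1)$ uniformly on $[0,t_k]$. So $(\sigma_k^{st_k})$ is slow for each $s\in[0,1]$.

Fix a limit. Let $\delta_i(s)$ be the amplitude of $\Psi_i$ on local objects, from $(\sigma_k^{st_k})$ to $(\tau_{i,k}^{st_k})$. It is continuous in $s$, and $\delta_i(0)\le1/20$. By the Lipschitz bounds, (3) and \eqref{eq:sector} apply with $t=\lim st_k$. So by Lemma \ref{lem:phase}(2), $\delta_i(s)\le1/8$ implies $\delta_i(s)\le\eta+1/20<1/8$. Hence $\delta_i(1)<1/8$.

We claim that $m_k\le2C_0\,m_{\sigma_k^{t_k}}$ for large $k$. Otherwise, for infinitely many $k$ there is a $\sigma_k^{t_k}$-semistable $E_k$, of phase in $[0,1]$, with $m_k(E_k)>2C_0|Z_k^{t_k}(E_k)|$. Take a limit along these $k$, with $\nu_k=m_k(E_k)$. We obtain $0\ne E\in\widehat\cP(\theta)$ with $m(E)\ge2C_0|Z^t(E)|$. Let $E_j$ be the local factors given by Lemma \ref{lem:fitting}. Since $\delta_i(1)<1/8$, each satisfies \eqref{eq:sector}. Thus
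\[
m(E)\le\sum m(E_j)\le C_0\sum|Z^t(E_j)|=C_0|Z^t(E)|,
\]
a contradiction.

By the claim and maximality, $t_k=1$ for large $k$. Put $\sigma'_k=\sigma^1_k$. The last assertion is Lemma \ref{lem:phase}(2) with $\epsilon=0$.
\end{proof}

\subsection{Adiabatic sequences}
Give $D^b(P)$ the sequence $(\tau_k)$ of Proposition \ref{prop:model}, with parameter $b=k$. For $K,E\in\cD$, let $\cHom(K,E)\in D^b(P)$ be the relative Hom complex.

\begin{definition}
A slow sequence is \emph{adiabatic} if $\cHom(K,-)$ is bounded for every $K$, and there are $K_0$ and $C$ with the following property. We have $m_k(E)\le Cm_{\tau_k}(\cHom(K_0,E))$, and $\cHom(K_0,E)\in[\alpha,\beta]$ implies $E\in[\alpha-C,\beta+C]$.
\end{definition}

A slow sequence that is comparable with an adiabatic one is adiabatic.

\begin{lemma}\label{lem:adia}
\begin{enumerate}
\item For fixed $\bb$, the sequence $\tau_{(\bb,k)}$ on $\bP\times P$ is adiabatic. So is a sequence induced from an adiabatic one by an $\eta_0$-good functor.
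\item Every $P$-linear functor between adiabatic sequences is bounded.
\item On $z$-local objects, such a functor depends only on the restriction of its kernel over $U=\{z\neq0\}$. Triangles of kernels over $U$ give triangles in the limit.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Boundedness of $\cHom(K,-)$ can be checked on generators. So the first claim follows from Proposition \ref{prop:model}(2),(3) for $\bb=0$, and then from (4) in general. For an induced sequence use $\cHom(\Phi^LK,E)=\cHom(K,\Phi E)$ and Proposition \ref{prop:induce}. The amplitude of $\OO(1)$ is at most $2\eta_0+o(1)$, and hence $o(1)$, by the two parts of Lemma \ref{lem:phase}.

(2) This follows from $\cHom(K_0,FE)=\cHom(F^LK_0,E)$.

(3) A kernel that vanishes over $U$ is killed by a power of $z$, so its functor kills local objects. Restriction to $U$ is the Verdier quotient by such kernels.
\end{proof}

\section{Wall crossing}\label{sec:wall}

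We now prove the main theorem. Fix an elementary wall crossing. Replacing $\lambda$ by its inverse if necessary, assume $d=\kappa_+-\kappa_-\ge0$.

\begin{theorem}\label{thm:main}
Let $j\in\ZZ$. Along the decomposition
\[
D^b(\cX_+)\simeq\cG_{[j,j+\kappa_+)}=\langle\cZ_j,\dots,\cZ_{j+d-1},\cG_{[j+d,j+\kappa_+)}\rangle,\qquad\cG_{[j+d,j+\kappa_+)}\simeq D^b(\cX_-),
\]
we have $\Sd(\cX_+)=\Sd(\cF)*\cdots*\Sd(\cF)*\Sd(\cX_-)$, with $d$ factors $\Sd(\cF)$. For $d=0$ this means $\Sd(\cX_+)=\Sd(\cX_-)$.
\end{theorem}

We first keep the volume of $Y$ large and shrink the fibers of $\cX_\pm\to Y$, until the stability condition is described by the window alone. We then split off the categories $\cZ_j$ one at a time.

\subsection{Standard sequences}
Cover $Y$ by finitely many charts $U_i=\{z_i\ne0\}$ which satisfy Lemma \ref{lem:chart} for both $\cX_+$ and $\cX_-$. Complete them to a cover of $P$ by open sets disjoint from $Y$. For these extra sets all local objects on $\cX_\pm$ vanish, so we take $\cE_i=0$ and ignore them. Write $\Gamma_i$, $\PP_i$, $\cW_i$, $f_i$ for the data attached to $\cX_+$.

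Let $N$ be divisible by the orders of all $\Gamma_i/\lambda$, and by the weights of all chart coordinates. Let $R=\bigoplus\OO(\chi)$, where $\chi$ runs through representatives modulo $N$ of the characters of $T/\lambda$. Over $U_i$ it is a multiple of the regular representation of $\Gamma_i/\lambda$. In particular it defines a generating bundle on $\cF$.

Let $\cG=\cG_{[j,l)}$ with $\kappa_-\le l-j\le\kappa_+$. For a central chart, let $G_i=\bigoplus\OO(\chi)\in\cG$, summed over lifts to $T$ of the characters of $\Gamma_i$ with $j\le|\chi|<l$. For a noncentral chart we have $\fX_{U_i}=\cX_{\pm,U_i}$. There let $G_i\in\cG$ be any object which restricts to $\bigoplus_{\chi\in\cW_i}\OO(\chi)$. Over such a chart every $\OO(\chi)$ is a summand of $G_i$.

\begin{definition}
An adiabatic sequence on $\cG$ is \emph{standard} if, in every limit and on $z_i$-local objects, $\cHom(G_i,-)$ has amplitude $0$ and kills no nonzero object.
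\end{definition}

\begin{lemma}\label{lem:std}
The $k$-th terms of two standard sequences lie in the same component for large $k$.
\end{lemma}

\begin{proof}
The sequences are comparable by Lemma \ref{lem:adia}(2). By Lemma \ref{lem:phase}(1), the identity has amplitude $0$ on local objects in both directions. By Proposition \ref{prop:exact} the distance tends to $0$. Apply Lemma \ref{lem:close}.
\end{proof}

\subsection{Shrinking the fibers}

\begin{proposition}\label{prop:shrink}
For every $j$ there is a standard sequence on $\cG_{[j,j+\kappa_\pm)}$ contained in $\Sd(\cX_\pm)$.
\end{proposition}

\begin{proof}
The proof does not use the sign of $d$. By symmetry and Proposition \ref{prop:dagger}, it suffices to treat $\cX_+$ and $j=0$.

\textbf{Step 1: Local models.}
Choose a quasi-finite map $g\colon\cX_+\to P'$ to a projective space. Over $U_i$ we have the finite map
\[
f'_i=(f_i,g)\colon\cX_{+,U_i}\to\PP_i\times P'\times U_i .
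\]
Push forward the structure sheaf along the graph of $\cX_{+,U_i}\to\PP_i$, and extend the result to a coherent sheaf on $\PP_i\times\cX_+$. This kernel defines a $P$-linear functor $\Psi'_i\colon D^b(\cX_+)\to D^b(\PP_i\times P'\times P)$ which equals $f'_{i*}$ over $U_i$. Let $\Psi_i$ be its composition with the pushforward along $P'$. The targets carry the families $\tau_{(b,b',k)}$ and $\tau_{(b,k)}$.

On local objects, $\Psi'_i\Psi_i'^L$ is the tensor product with $f'_{i*}\OO$. Since $g$ is quasi-finite, Lemma \ref{lem:res} applies to this sheaf with $\bP=\PP_i$. Extend the resulting sheaves to $P'\times P$ and resolve them by line bundles. By Proposition \ref{prop:model}(2) and Lemma \ref{lem:adia}(3), in every limit $\Psi'_i\Psi_i'^L$ lowers phases by at most $C/b'$, for all $b\ge0$ and $b'\ge1$. Since $f_i$ is finite, the same argument with $\bP=P'$ gives the bound $C/b$, for all $b'\ge0$ and $b\ge1$. For $B$ large, we conclude that $\Psi'_i\Psi_i'^L$ lowers phases by at most $\eta_0$ whenever $\max(b,b')\ge B$.

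By the vanishing in Lemma \ref{lem:chart}, Lemma \ref{lem:res} also applies to $f_{i*}\OO$ with $\bP=\PP_i$. So in every limit $\Psi_i\Psi_i^L$ does not lower the phases of local objects, for any $b\ge0$.

\textbf{Step 2: Global central charges.}
Let $c(b;u)$ be the polynomial of Proposition \ref{prop:model}(1) for the weights $a_0,\dots,a_m$, and put $\Pi=\prod(1-u^{a_i})$. At every root of $\Pi$ other than $1$, the polynomial $c$ vanishes. By interpolation there is thus a polynomial
\[
\tilde c(b;u)=\sum_l\tilde c_l(b)u^l\equiv c(b;u)\pmod\Pi
\]
which vanishes at all $N$-th roots of unity other than $1$. Put
\[
Z_k^{b,b'}(E)=\sum_l\tilde c_l(b)\,Z_{\tau_{(b',k)}}\big((g,h)_*(E\otimes R^\vee(-l\xi))\big).
\]
Define $Z_k^b$ in the same way, using $h$ and $\tau_k$. Both are linear combinations of functions $Z_{\tau_k}\circ\cHom(K,-)$, with coefficients polynomial in $b,b'$ and independent of $k$. So they satisfy the estimates required in Theorem \ref{thm:lift}, for any adiabatic sequence.

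Let $E$ be $z_i$-local, and consider the linear form
\[
u^l\longmapsto Z\big((g,h)_*(E\otimes R^\vee(-l\xi))\big).
\]
The Koszul complex of the chart coordinates is exact on $\cX_{+,U_i}$. After tensoring with $R^\vee$, its terms are sums of bundles $R^\vee(-l\xi)$. So the form kills the ideal $(\Pi)$ in a central chart. In a noncentral chart it kills $(1-u^e)$, where $e$ is the weight of $x_0$. Modulo $1-u^e$ we have
\[
\tilde c\equiv\frac{m!\prod a_i}{e}\,(1+u+\dots+u^{e-1}),
\]
and $1+\dots+u^{e-1}$ is the polynomial attached to $\PP_i$.

In both cases $Z^{b,b'}(E)$ is a positive multiple of $Z(\Psi'_iE)$, and $Z^b(E)$ is the same multiple of $Z(\Psi_iE)$. The factor depends only on $i$, and we rescale the model by it.

\textbf{Step 3: The path.}
Let $V$ be a sum of line bundles $\OO(\chi)$ which contains a lift of every element of every $\cW_i$. It is generating. Enlarge $B$ so that
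\[
\sigma_k=\big((g,h)_*(V^\vee\otimes-)\big)^\sharp\,\tau_{(B,k)}
\]
is defined and lies in $\Sd(\cX_+)$ for large $k$. This sequence is adiabatic.

For any adiabatic sequence, the object $K_0$ is generated over $U_i$ by the $\OO(\chi)$ with $\chi\in\cW_i$. Hence on $z_i$-local objects
\begin{equation}\label{eq:gen}
m(E)\le C\sum_{\chi\in\cW_i}m\big(h_*E(-\chi)\big).
\end{equation}
The right side is obtained from $\Psi_iE$, and from $\Psi_i'E$, by bounded functors. This gives the mass estimate in Theorem \ref{thm:lift}(1). The adjoints are bounded by Lemma \ref{lem:adia}(2).

For $\chi\in\cW_i$ the functor $E\mapsto(g,h)_*E(-\chi)$ has amplitude at most $\eta_0$ for $\sigma_k$. By Proposition \ref{prop:model}(3), $\Psi_i'$ therefore has amplitude at most $\eta_0$ on local objects at $(b,b')=(0,B)$. Apply Theorem \ref{thm:lift} to the functors $\Psi'_i$ along the two segments
\[
(0,B)\longrightarrow(B,B)\longrightarrow(B,0).
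\]
We get an adiabatic sequence in $\Sd(\cX_+)$ for which $\Psi'_i$ has amplitude at most $\eta_0$ at $(B,0)$. By Proposition \ref{prop:model}(3), the same holds for $\Psi_i$ at $b=B$.

Apply Theorem \ref{thm:lift} again, now to the functors $\Psi_i$, with $b$ going from $B$ to $0$ and with $\eta=0$. For the resulting sequence, $\Psi_i$ has amplitude $0$ at $b=0$. It is standard by Proposition \ref{prop:model}(3) and \eqref{eq:gen}.
\end{proof}

\subsection{Splitting off the center}

\begin{proposition}\label{prop:split}
Let $\kappa_-<l-j\le\kappa_+$, and write $\cG=\cG_{[j,l)}=\langle\cZ_j,\cG'\rangle$. Suppose a component $\Sigma'\subset\Stab(\cG')$ contains a standard sequence $(\sigma'_k)$. Then $\Sd(\cF)*\Sigma'$ contains a standard sequence on $\cG$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A standard sequence on $\cG$.}
Let $V=R(j\xi)\in\cG$, and consider
\[
\Phi=(\cHom(V,-),\pr_2)\colon\cG\to D^b(P)\times\cG',\qquad\Phi^L(A,B)=(V\otimes A)\oplus B .
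\]
On $\cZ_j\simeq D^b(\cF)$ the functor $\cHom(V,-)$ is $\cHom(R,-)$, because the functions of weight $0$ on $S_-$ come from $W^\lambda$. So the image of $\Phi^L$ generates $\cG$.

Besides the identity of $\cG'$, the functor $\Phi\Phi^L$ has three components:
\[
A\mapsto\cHom(V,V)\otimes A,\qquad A\mapsto\pr_2(V\otimes A),\qquad B\mapsto\cHom(V,B).
\]
Let $\rho$ be the right adjoint of the third, and let $G_i$ be the objects attached to $\cG'$. Then
\[
\cHom(G_i,\pr_2(V\otimes A))=\cHom(G_i,V)\otimes A,\qquad\cHom(G_i,\rho A)=\cHom(\cHom(V,G_i),A).
\]
Over $U_i$, the objects $V$ and $G_i$ are vector bundles on $\fX$, and pushforward from $\fX$ to $P$ is exact. So the relative Hom complexes between them are sheaves on $U_i$. In a limit, tensoring with a sheaf on $P$ does not lower phases, and its right adjoint does not raise them.

Since $(\sigma'_k)$ is standard, Lemma \ref{lem:phase}(1) shows that none of the three components lowers the phases of local objects. By Proposition \ref{prop:exact}, $\Phi$ is $o(1)$-good for $(\tau_k,\sigma'_k)$. The sequence $\sigma_k=\Phi^\sharp(\tau_k,\sigma_k')$ is standard, because over $U_i$ the object attached to $\cG$ has the same summands as $V\oplus G_i$.

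\textbf{Step 2: Making the center light.}
Fix a large $k$. Put $\sigma'=\sigma'_k$ and $\sigma_\cF=\cHom(R,-)^\sharp\tau_k\in\Sd(\cF)$. For $n\ge1$ let
\[
\sigma^{(n)}=\Phi^\sharp(n^{-1}\tau_k,\sigma'),
\]
where $n^{-1}$ rescales the central charge. These stability conditions are within $2\eta_0$ of $\sigma^{(1)}=\sigma_k$, so they lie in its component.

We apply Section \ref{sec:supp} to the sequence indexed by $n$, with a point as the base. Every object is then local and every sequence is slow. The model is $\pr\colon\cG\to\cZ_j\times\cG'$, with the paths
\[
\tau^t_n=(n^{-1}e^{-i\pi St}\sigma_\cF,\ \sigma'),\qquad Z^t_n=Z_{\tau_n^t}\circ\pr .
\]
Here $S$ is so large that \eqref{eq:glue} holds at $t=1$.

The cone of $\cHom(V,E)\to\cHom(V,\pr_1E)$ has $\tau_k$-mass at most $Cm_{\sigma'}(\pr_2E)$. It follows that $m_{\sigma^{(n)}}$ and $m_{\tau_n^0}\circ\pr$ agree up to a factor bounded independently of $n$. After division by $n$, this cone is negligible. So in every limit $\Phi\cong(\cHom(V,-)\times\mathrm{id})\circ\pr$. By Lemma \ref{lem:phase}(1), $\pr$ has amplitude at most $2\eta_0$ there.

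The inclusions of $\cZ_j$ and $\cG'$ are bounded, and so is the right adjoint of the first inclusion. This adjoint multiplies the masses of objects of $\cG'$ by $O(1/n)$, so it kills $\widehat{\cG'}$. Hence the decomposition of $\widehat\cG$ is completely orthogonal, and $\pr$ is an equivalence in every limit.

Theorem \ref{thm:lift} therefore applies with $\eta=0$. It gives a sequence in the component of $\sigma_k$ for which $\pr$ has amplitude $0$ towards $\tau^1$ in every limit. The gluings $\pr^\sharp\tau_n^1$ form a comparable sequence with the same property. By Lemma \ref{lem:phase}(1) and Proposition \ref{prop:exact}, the distance between the two tends to $0$. By Lemma \ref{lem:close}, $\sigma_k\in\Sd(\cF)*\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:shrink}, $\Sd(\cX_-)$ contains a standard sequence on $\cG_{[j+d,j+\kappa_+)}$. Apply Proposition \ref{prop:split} $d$ times. Then $\Sd(\cF)*\cdots*\Sd(\cF)*\Sd(\cX_-)$ contains a standard sequence on $\cG_{[j,j+\kappa_+)}$. So does $\Sd(\cX_+)$, by Proposition \ref{prop:shrink}. Lemma \ref{lem:std} identifies the two components.
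\end{proof}

\subsection{Root stacks}
Let $C$ be a smooth divisor on a smooth projective variety $X$. Let $\uX=\sqrt[n]{(X,C)}$, let $\mathcal C\subset\uX$ be the root of $C$, and put $\rho_j=\OO(-j\mathcal C)$. By \cite{IU15},
\begin{equation}\label{eq:root}
D^b(\uX)=\langle D^b(C)\rho_1,\dots,D^b(C)\rho_{n-1},D^b(X)\rangle .
\end{equation}

For a surface we use the following results of \cite[Sections 4 and 5]{LS24}. The tilt stability conditions $\sigma_{B,H}$ have central charge $Z_{B,H}=-\int e^{-B-iH}\ch$. They have the support property for the Chen--Ruan lattice, which here agrees rationally with the numerical one. A stability condition with central charge $Z_{B,H}$, for which all simple zero-dimensional sheaves are stable of phase $1$, equals $\sigma_{B,H}$. As explained there, this lets one deform $(B,H)$, so the $\sigma_{B,H}$ form a connected family.

\begin{theorem}\label{thm:root}
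Along \eqref{eq:root} we have $\Sd(\uX)=\Sd(C)*\cdots*\Sd(C)*\Sd(X)$. If $\dim X=2$, this component contains every $\sigma_{B,H}$.
\end{theorem}

\begin{proof}
Let $s$ be the section of $\OO(C)$ that defines $C$. Let
\[
W=\{(u,v)\in\mathbb A^1\times\operatorname{Tot}\OO(C):u^nv=s\},
\]
where $u$ has weight $-1$ and $v$ has weight $n$ under $T=\lambda=\Gm$. This is an elementary wall crossing with $Y=\cX_-=X$, $\cX_+=\uX$, $\cF=C$ and $\OO(j)=\rho_j$. For $j=1$, the decomposition in Theorem \ref{thm:main} is \eqref{eq:root}. This proves the first claim.

Now let $X$ be a surface. Choose a finite map $X\to\PP^2$ with hyperplane class $H$. Let $V=(\rho_0\oplus\dots\oplus\rho_{n-1})^{\otimes2}$, and let $\sigma_b=\Phi^\sharp\tau_b\in\Sd(\uX)$ be the induced stability condition.

Each twisted sector is a curve. On it the orbifold Chern character of $V$ is the square of a class without constant term, so it vanishes. On $\PP^2$ we have $Z_{\tau_b}=2\int e^{(1/2-ib)H}\ch$. By Riemann--Roch \cite{Toe99}, there are a real divisor class $B$ and a real number $\beta$, independent of $b$, such that $-Z_{\sigma_b}$ is a positive multiple of
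\[
-\ch_2^B+\big(\tfrac12b^2H^2-\beta\big)\ch_0+ibH\cdot\ch_1^B .
\]
For large $b$ this becomes $Z_{B,tH}$, for some $t>0$, after rescaling the imaginary part. So it suffices to show that for large $b$ every simple zero-dimensional sheaf $E$ is $\sigma_b$-stable of phase $0$.

All zero-dimensional sheaves are semistable of phase $0$, by Proposition \ref{prop:model}(5) and Lemma \ref{lem:phase}(2). Let $A$ be a stable factor of $E$. Its mass is bounded independently of $b$ and $E$. By Proposition \ref{prop:model}(2),(4), the same holds for $m_{\tau_0}((\Phi A)(l))$ with $|l|\le b$, and hence for $\dim H^*(\PP^2,(\Phi A)(l))$.

By Beilinson's theorem, the objects $\Phi A$ form a bounded family. If one of their cohomology sheaves had positive-dimensional support, uniform Serre vanishing would contradict the bound at $l=\lfloor b\rfloor$, for $b$ large. So $A$ has zero-dimensional support. Being semistable of phase $0$, it is a sheaf. The Jordan--H\"older filtration of $E$ is therefore a filtration by subsheaves, and $E$ is stable.
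\end{proof}

We finish with some further cases of Theorem \ref{thm:main}.

\begin{example}
(1) Let $Z$ be a smooth subvariety of a smooth projective variety $X$. Let $(I_j)$ be a filtration by ideals which locally assigns weights $a_0,\dots,a_m$ to equations of $Z$. Then $W=\Spec_X\bigoplus_{j\in\ZZ}I_j$ is an elementary wall crossing with weights $(a_0,\dots,a_m,-1)$, and $\cX_+$ is the stack-theoretic weighted blow-up. Its large volume component is glued from $\Sd(X)$ and $\sum a_i-1$ copies of $\Sd(Z)$.

(2) Let a torus act on a vector space with projective GIT quotients. Let $W$ be the semistable locus at a general point of a wall between two nonempty chambers. Then $W^\lambda$ is open in a linear subspace, so it is connected. The theorem thus applies to every such wall of the secondary fan.

(3) If $d=0$, two different windows give an autoequivalence of $D^b(\cX_+)$. The group generated by these autoequivalences and by line bundles preserves $\Sd(\cX_+)$.
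\end{example}

\end{document}
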